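\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\oX}{\overline X}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}
\title[Polynomial uniformity and Vojta]{Polynomial uniformity for abelian varieties\\ and Vojta's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
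\setcounter{tocdepth}{1}

Let $A$ be an abelian variety of dimension $g$ over a number field $K$ of degree $d$. {\sc Abramovich} and {\sc V\'arilly-Alvarado} \cite{AV2} deduced from {\sc Vojta}'s conjecture that, once $K$ and $g$ are fixed, a principally polarized $A$ carries no full level structure of large level. We bound torsion, isogenies, endomorphism rings and congruences as well, and our bounds are powers of $d$. We assume a weak form of {\sc Vojta}'s conjecture whose constants grow at most polynomially with the degree of the point (Conjecture~\ref{conj}).

Homomorphisms and isogenies are taken over $\Qb$, and $\disc\End(A)$ is the discriminant of the form $\Tr(ff'\mid H_1(A,\ZZ))$.

\begin{thmintro}\label{A}
Assume Conjecture~\ref{conj}. For every $g$ there is a constant $c$ such that the following hold for all abelian varieties $A,B$ of dimension at most $g$ over any number field $K$ of degree $d$.
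\begin{enumerate}
\item $|\disc\End(A)|\le(2d)^c$.
\item If $A$ and $B$ are isogenous, there is an isogeny $A\to B$ of degree at most $(2d)^c$.
\item $\#A(K)_{\rm tors}\le(2d)^c$. In particular $A$ has no full level-$m$ structure with $m>(2d)^c$.
\item If $A[\ell]\simeq B[\ell]$ as Galois modules for a prime $\ell>(2d)^c$, then $A$ and $B$ are isogenous.
\end{enumerate}
\end{thmintro}

Behind Theorem~\ref{A} is an unconditional result, which turns any inequality of {\sc Szpiro} type into a bound on isogeny classes. Let $X_g/\QQ$ be the moduli space of principally polarized abelian varieties of dimension $g$ with a basis of the $3$-torsion that is symplectic up to a scalar. For $x\in X_g(\Qb)$, let $A_x$ be the corresponding abelian variety over $k=\QQ(x)$. Let $h(A_x)$ be the maximum of $1$ and its stable Faltings height, and put
\[
r(x)=\frac1{[k:\QQ]}\Big(\log|\disc k|+\sum_{\mathfrak p\text{ bad for }A_x}\log N\mathfrak p\Big).
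\]

\begin{thmintro}\label{B}
For every $g$ there is an integer $c$ with the following property. Let $S\colon[1,\infty)\to[2,\infty)$ be nondecreasing, with $S(x)\ge x$, and suppose that
\begin{equation}\tag{Sz}\label{Sz}
h(A_y)\le S([\QQ(y):\QQ])\,(1+r(y))\qquad\text{for all }y\in X_{16g}(\Qb).
\end{equation}
Put $T(x)=S(x^c)^c$, and let $T^{\circ c}$ be its $c$-th iterate. Then for every number field $K$ of degree $d$, an isogeny class contains at most $T^{\circ c}(2d)$ points of $X_g(K)$.
\end{thmintro}

\tableofcontents

\section{Introduction}

\subsection{Uniformity for abelian varieties}
{\sc Merel} \cite{Me} bounded the torsion of elliptic curves in terms of $d$. In higher dimension the known general bounds depend on $A$. For instance, {\sc Masser} and {\sc W\"ustholz} \cite{MW1,MW2,MW3} bound isogenies and endomorphisms by powers of $d\,h(A)$. Theorem~\ref{A} removes the height from such estimates.

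Part (1) is a polynomial form of {\sc Coleman}'s conjecture on endomorphism rings. {\sc R\'emond} \cite{Re} showed that the qualitative conjecture implies uniform bounds for torsion and isogenies. Read backwards, (1) is a lower bound for Galois orbits. For CM points such a bound is a theorem of {\sc Tsimerman} \cite{Ts}. For other points with extra endomorphisms, bounds of this kind are the arithmetic input required in work on the Zilber--Pink conjecture \cite{DO}.

The closest results are recent. {\sc Looper} and {\sc Yap} \cite{LY} proved uniform boundedness of torsion over complex function fields. {\sc Gao} and {\sc Gu} \cite{GG} proved it over number fields under a higher dimensional {\sc Szpiro} conjecture, related to that of {\sc Hindry} \cite{Hi}. {\sc Turcas} \cite{Tu} derived {\sc Serre}'s uniformity for elliptic curves in bounded degree from the {\sc Bombieri--Lang} conjecture.

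{\sc Turcas} also reports that {\sc Alp\"oge} has announced a proof of {\sc Vojta}'s conjecture, together with a bound of order $d^4$ in {\sc Serre}'s question for elliptic curves. We do not use that announcement, and we do not know whether it yields Conjecture~\ref{conj}. Thus Theorem~\ref{A} is conditional, and its hypothesis asks for more uniformity in the degree than that of \cite{AV2}. Under the hypothesis of \cite{AV2}, our proof gives (1)--(4) with some function of $g$ and $d$ in place of $(2d)^c$.

\subsection{Conductors and discriminants}
As in \cite{AV2}, we show that the two terms of $r(x)$ are small compared with the height. Two new difficulties arise. Isogenies do not force high multiplicities at the bad primes. Also, the discriminant of the field must be controlled with only a polynomial loss in $d$.

We treat both terms by one argument. Suppose that $X_g(K)$ has many isogenous points, and identify their de Rham cohomology groups by isogenies. At a bad prime they share one monodromy operator. At a ramified prime they share one crystalline isomorphism with their conjugates under inertia. In either case the points lie on a common $p$-adic analytic set, defined by a horizontal section of a Gauss--Manin connection. A determinant then shows that these primes have small total weight, unless the section is algebraic (\S\S\ref{s:det} and~\ref{s:disc}).

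The determinant method is that of {\sc Bombieri} and {\sc Pila} \cite{BP}, and its combination with Weierstrass division resembles \cite{BN}. Relations at places of bad reduction are familiar from the $G$-function method of {\sc Andr\'e} \cite{An}.

\subsection{Non-rigid families}
Algebraic horizontal sections do occur. They come from constant factors, and from the non-rigid families found by {\sc Faltings} \cite{Fa2}. To deal with them we change the abelian varieties. We place many of our points on a subvariety of small degree, and alter the Hodge structure on the part of the family that does not move (\S\ref{s:norm}). This operation is a relative of {\sc van Geemen}'s half twist \cite{vG}. It is transcendental, but we show that the new family is defined over an extension of polynomial degree. We apply \eqref{Sz} to the new fibres.

Finally, an endomorphism ring of large discriminant produces many isogenous principally polarized varieties (Lemma~\ref{many}). Gluing along torsion is used for a similar purpose in \cite{Tu}, for squares of elliptic curves.

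\section{Preliminaries}

\subsection{Heights and degrees}
We regard $\Qb$ as a subfield of $\CC$. For a place $v$ of a number field $L$, the absolute value $|\cdot|_v$ extends a standard one on $\QQ$, and $w_v=[L_v:\QQ_v]/[L:\QQ]$. If $v$ is finite, $p=p_v$ is its residue characteristic and $\CC_v$ is a completed algebraic closure of $L_v$. Tuples, matrices and polynomials carry the maximum norm, and the height of $z$ is $\sum_vw_v\log^+|z|_v$. If $z\ne0$, the height also bounds $\sum_vw_v\log^+|z|_v^{-1}$.

The degree of an algebraic set is the sum of the degrees of the closures of its components, in a fixed embedding of the ambient variety. We use B\'ezout's inequality without comment. A variety of degree $\delta$ is cut out by equations of degree at most $\delta$, whose differentials span the conormal space at each smooth point. Implied constants depend only on the dimension of the abelian varieties, except in \S\S\ref{s:V} and~\ref{s:det}.

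\subsection{Moduli spaces}
Write $X=X_g$. Let $H$ be the first de Rham cohomology of the universal family, with Hodge subbundle $\Fil$. Fix a smooth projective toroidal compactification $\oX$ over $\ZZ[1/3]$ with simple normal crossings boundary. Both bundles extend to $\oX$, and the Gauss--Manin connection $\nabla$ has logarithmic poles and nilpotent residues. The Kodaira--Spencer map from the logarithmic tangent bundle to $\Hom(\Fil,H/\Fil)$ is injective on every fibre. For these facts see \cite[III.9, IV--VI]{FC}.

Any Weil height of $x\in X(\Qb)$ is $O(h(A_x))$ \cite{Fa1}. The Chern form of the Hodge metric on $\det\Fil$ is positive, and it computes degrees in the Baily--Borel compactification \cite{Mu}.

Let $X'=X'_g$ parametrize points of $X$ together with an automorphism $\iota$ of the polarized abelian variety such that $\iota^2=-1$. It is smooth over $\QQ$, and finite and unramified over $X$. An \emph{$\iota$-isogeny} is an isogeny commuting with $\iota$. For $y\in X'(\Qb)$, the symbols $A_y$ and $r(y)$ refer to the image of $y$ in $X$.

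\subsection{Homomorphisms}
For a homomorphism $f$ of polarized abelian varieties, let $f^\dagger$ be its adjoint and put $|f|^2=\Tr(f^\dagger f)$. If the polarizations are principal and $f\ne0$, then $|f|\ge1$.

\begin{lemma}\label{MW}
Let $[K:\QQ]=d$, let $x,y\in X(K)$ be isogenous, and put $\eta=h(A_x)+\log 2d$.
\begin{enumerate}
\item All homomorphisms $A_x\to A_y$ are defined over $K$. They are spanned over $\QQ$ by elements with $|f|\le(2d\,h(A_x))^{O(1)}$. Moreover $h(A_y)=O(\eta)$.
\item At most $(2d\,h(A_x))^{O(1)}$ points of $X(K)$ are isogenous to $x$.
\item If $x,y$ lie in a fixed affine open set with a fixed frame of $H$, then the matrix of $f^*\colon H_y\to H_x$ has height $O(\eta+\log(1+|f|))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (1) is in \cite{Si2}. The others are the isogeny and endomorphism estimates, with their polynomial dependence on $d$ \cite{MW1,MW2,MW3,GR}, combined with Minkowski's second theorem.

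For (2), the degree is a nonzero polynomial of degree $2g$ on $\Hom(A_x,A_y)$. So there is an isogeny $f$ with $|f|\le R=(2d\,h(A_x))^{O(1)}$. The polarized variety $A_y$ is determined by $\ker f$ and $f^\dagger f$, and each has $R^{O(1)}$ possibilities.

For (3), norm $H$ at the infinite places by the Hodge metric. At the finite places, use the extension of $H$ to the Faltings--Chai compactification over $\ZZ$. The resulting lattice in the cohomology of a semistable abelian variety is functorial \cite[III.9]{FC}, \cite[\S1]{MP}. Hence $f^*$ has norm at most $1$ at finite places, and at most $|f|$ at infinite places. The logarithmic norms of the frame and its dual at $x$ are $O(\log^+|x|_v)$, plus a constant at finitely many places. At infinity this uses the moderate growth of the Hodge metric. Summing over $v$ gives (3).
\end{proof}

\subsection{Large finite sets}

\begin{lemma}\label{closure}
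Let $T$ be nondecreasing on $[2,\infty)$ with $T(x)\ge x^2$. Let $t\ge2$ and $\Theta=T^{\circ(2N+2)}(t)$. Let $\cP\subset\mathbb P^N(\Qb)$ be a finite set with more than $\Theta$ points. Then there are $\delta\in[t,\Theta]$ and an irreducible variety $Z$, of positive dimension and degree at most $\delta$, such that:
\begin{enumerate}
\item $\#(\cP\cap Z)\ge\#\cP/\Theta$;
\item a hypersurface of degree at most $T(\delta)$ that does not contain $Z$ contains fewer than $\#(\cP\cap Z)/T(\delta)$ points of $\cP\cap Z$.
\end{enumerate}
In particular $\#(\cP\cap Z)>T(\delta)$, and a form of degree at most $T(\delta)$ vanishing on $\cP\cap Z$ vanishes on $Z$.
\end{lemma}

\begin{proof}
Put $t_0=t$ and $t_{j+1}=t_jT(t_j)$. Start with $Z_0=\mathbb P^N$. If (2) fails for $Z_j$ with $\delta=t_j$, intersect with an offending hypersurface. Some component $Z_{j+1}$ has degree at most $t_{j+1}$ and retains a proportion at least $t_{j+1}^{-2}$ of the points. Since $\prod_{j=1}^Nt_j^2\le t_N^4\le\Theta$, the process stops before reaching a point. To see that $\#(\cP\cap Z)>T(\delta)$, apply (2) to a hyperplane through one of the points.
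\end{proof}

\section{Vojta's conjecture and Szpiro's inequality}\label{s:V}

Let $N^{(1)}(D,x)$ be the truncated counting function, normalized by the degree of $x$. Let $d(x)$ be the logarithm of the root discriminant of the field of definition of $x$.

\begin{conjecture}[{\sc Vojta}, with polynomial dependence on the degree]\label{conj}
Let $V$ be a smooth projective variety over a number field $k$, let $D$ be a simple normal crossings divisor with $K_V+D$ big, and let $h_V$ be an ample height. There are a constant $C$ and a proper closed subset of $V$ outside which every $x\in V(\Qb)$ satisfies
\[
h_V(x)\le\big(2[k(x):k]\big)^C\big(N^{(1)}(D,x)+d(x)+1\big).
\]
\end{conjecture}

This follows if the truncated inequality of \cite[Conjecture 2.3]{Vo2} holds for points of all degrees at once, with any fixed coefficient in front of $d(x)$. Uniformity of that kind is part of {\sc Vojta}'s first formulation \cite[Conjecture 5.2.6]{Vo1}. For $\mathbb P^1$ with three points removed, Conjecture~\ref{conj} is a weak form of the uniform $abc$ conjecture of \cite{GS}.

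\begin{lemma}\label{VtoS}
Conjecture~\ref{conj} implies \eqref{Sz} in each dimension, with $S(d)=(2d)^{C}$ for some $C$. The bounded degree conjecture \cite[Conjecture 2.3]{Vo2} implies \eqref{Sz} for some function $S$.
\end{lemma}

\begin{proof}
We use Noetherian induction, as in \cite{AV2}. Let $W\subset X_{\Qb}$ be closed, irreducible and of positive dimension. Choose a projective resolution $W'\to W$ and a simple normal crossings compactification $(V,D)$ of $W'$. Then $K_V+D$ is big \cite{Zu,AV1}. Outside a fixed finite set of primes, a point above $x$ meets $D$ only where $A_x$ has bad reduction. So on a dense open subset of $W$ we have $N^{(1)}(D,x)+d(x)\ll r(x)+1$ and $h(A_x)\ll h_V(x)+1$. The conjecture gives the inequality outside a proper closed subset of $W$, to which induction applies. For the second statement, argue one degree at a time.
\end{proof}

\section{Horizontal sections through many points}\label{s:det}

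Fix a closed subvariety $Y\subset\mathbb A^N$ over $\QQ$, an $n\times n$ matrix $\omega$ of polynomial $1$-forms over $\QQ$, and an integer $c_0\ge1$. Constants in this section depend only on these data. Polydiscs are closed and centred at $0$, with radii in $p^{\QQ}$. We write $a\Delta$ for the polydisc $\Delta$ with its radii multiplied by $a$.

\begin{proposition}\label{det}
There is a constant $c$ with the following property. Let $t\ge c$ be an integer, let $\eta\ge1$, and let $L$ be a number field. Let $z_1,\dots,z_M\in Y(L)$ be distinct points of height at most $\eta$, with $M\ge t^c$. Let $\gamma,\pi$ be $n\times n$ matrices over $L$ of height at most $\eta$. Let $\Sigma$ be a finite set of finite places of $L$, with vectors $u_v\in\CC_v^n$ such that
\begin{equation}\label{lower}
\gamma u_v=0,\qquad\sum_{v\in\Sigma}w_v\log^+|\pi u_v|_v^{-1}\le t\eta .
\end{equation}
Suppose that for each $v\in\Sigma$ and each integer $s\ge t$ there is a list of at most $s^{c_0}$ pairs $(\Delta,F)$ such that:
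\begin{itemize}
\item $\Delta\subset\CC_v^N$ is a polydisc with radii in $[p^{-1},p^s]$;
\item $F$ is a vector of $n$ power series converging on $p^{1/t}\Delta$ and bounded there by $p^{s^{c_0}}$, with $dF+\omega F=0$ on $Y\cap p^{1/t}\Delta$;
\item each $z_i$ with $|z_i|_v\le p^s$ satisfies $z_i\in\Delta$ and $F(z_i)=u_v$ for some pair in the list.
\end{itemize}
Then at least one of the following holds.
\begin{enumerate}
\item[(i)] $\sum_{v\in\Sigma}w_v\log p_v\le\eta/t+t^c$.
\item[(ii)] There are an irreducible subvariety $Z\subset Y_{\Qb}$ and a vector $u\in\Qb^n$ with
\[
\omega|_Z\,u=0,\qquad\gamma u=0,\qquad\pi u\ne0 .
\]
Here $Z$ has degree at most $t^c$, contains at least $M/t^c$ of the $z_i$, and lies in every hypersurface of degree at most $t$ that contains all the $z_i$.
\end{enumerate}
\end{proposition}

\subsection{A local dichotomy}

\begin{lemma}\label{local}
Let $Z\subset\mathbb A^N$ be an irreducible variety over $\CC_v$, of dimension $e\ge1$ and degree at most $\delta$, with coordinates $\xi_1,\dots,\xi_N$. Let $\rho>1$ lie in $p^\QQ$ and let $m\ge1$ be an integer. Let $F$ be a vector of power series whose coefficient of $\xi^\alpha$ has norm at most $\rho^{-2|\alpha|}$. Then at least one of the following holds.
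\begin{enumerate}
\item[(a)] For some transcendence basis $\xi_I=(\xi_j)_{j\in I}$ of $\CC_v(Z)$, the Gauss norm in $\xi_I$ has an extension to $\CC_v(Z)$ with $|\xi|\le\rho$ and $|F(\xi)|\le\rho^{-m/\delta}$.
\item[(b)] On the set $\{\xi\in Z:|\xi|\le1,\ F(\xi)=0\}$, each polynomial with integral coefficients agrees with a convergent series with integral coefficients, in which every monomial has at most $e-1$ exponents $\ge\delta m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (a) fails. Let $\mathfrak a$ be the ideal of the Tate algebra $\CC_v\langle\xi\rangle$ generated by the equations of $Z$ and the entries of $F$. We claim that for each set $I$ of $e$ indices, $\mathfrak a$ contains an element of norm $1$ whose reduction is a polynomial in $\xi_I$ of degree at most $\delta m$. This implies (b). Indeed, division by these elements, for a graded monomial order, leaves an integral remainder in which no monomial is divisible by one of their leading monomials.

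If $\xi_I$ is algebraically dependent on $Z$, there is a relation of degree at most $\delta$, and the claim follows. Otherwise, consider the truncations of the entries of $F$ to degree less than $m$, together with the polynomials $a\xi_j^m$, where $|a|=\rho^{-m}$ and $1\le j\le N$. Call these polynomials $f_i$. The Gauss norm in $\xi_I$ has finitely many extensions to $\CC_v(Z)$, and the residue field of $\CC_v$ is infinite. So some integral linear combination $f$ of the $f_i$ has $|f|=\max|f_i|$ for every extension.

If $|f|\le\rho^{-m/\delta}$ for one extension, then $|\xi|\le\rho$. The tails of $F$ then have norm at most $\rho^{-m}$, and (a) holds. Hence $|f|>\rho^{-m/\delta}$ for every extension.

Let $Q(\xi_I,f)=0$ be the irreducible relation on $Z$, scaled to have norm $1$. It has degree at most $\delta$ in $f$, and at most $\delta m$ in $\xi_I$. The norm of $Q(\xi_I,0)$ is the product of $\min(1,|\beta|)$ over the roots $\beta$ of $Q(\xi_I,\cdot)$, so it exceeds $\rho^{-m}$. On the other hand, $f$ is congruent modulo $\mathfrak a$ to an element of norm at most $\rho^{-m}$, and therefore so is $Q(\xi_I,0)$. Subtracting that element and rescaling proves the claim.
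\end{proof}

\subsection{Proof of Proposition~\ref{det}}
Let $\kappa$ be a large multiple of $N$, to be chosen at the end. No exponent written $O(1)$ below depends on $\kappa$. Apply Lemma~\ref{closure} with $T(x)=x^\kappa$. We obtain an integer $\delta$ and a variety $Z\subset Y$ of dimension $e\ge1$, with the properties in the last sentence of (ii). After enlarging $L$, we may assume that $Z$ is defined over $L$. We suppose that there is no vector $u$ as in (ii), and prove (i).

\smallskip\noindent\emph{Step 1: a differential identity.}
Call $f\in L(Z)$ \emph{controlled} if it is a quotient of polynomials of degree $\delta^{O(1)}$ and height $\delta^{O(1)}\eta$. Let $z_I$ be a transcendence basis chosen among the coordinates. A controlled $f$ satisfies a nontrivial relation $Q(z_I,f)=0$ of degree $\delta^{O(1)}$, which we take of minimal degree in $f$. After denominators are cleared, such a relation can be tested at the points $z_i\in Z$. By Cramer's rule we may therefore choose $Q$ of height $\delta^{O(1)}\eta$. Applying this to the coordinates and differentiating, we see that the derivations $\partial_j=\partial/\partial z_j$, for $j\in I$, preserve controlled functions.

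Consider the $L(Z)$-span of the rows of $\gamma$ and of the matrices $\partial^\alpha(\omega(\partial_j))$ with $|\alpha|\le a$. These spaces increase with $a$, and they stabilize by $a=n$. The stable space is preserved by all $\partial_j$, so its reduced echelon basis is constant. Its annihilator consists of the $u$ with $\gamma u=0$ and $\omega|_Z\,u=0$. By assumption, then, it contains the rows of $\pi$. Cramer's rule gives matrices $A_0,A_{j,\alpha}$ with controlled entries such that
\begin{equation}\label{identity}
\pi=A_0\gamma+\sum_{j\in I,\ |\alpha|\le n}A_{j,\alpha}\,\partial^\alpha(\omega(\partial_j)).
\end{equation}
For every $I$, fix relations $Q$ as above for all entries of $A_{j,\alpha}$ and $\omega(\partial_j)$.

\smallskip\noindent\emph{Step 2: discarding places.}
Put $D=\delta^\kappa$ and $R=\binom{D+e}{e}$. The $R$ monomials of degree at most $D$ in one transcendence basis are linearly independent on the points $z_i\in Z$. Renumber so that their values at $z_1,\dots,z_R$ form an invertible matrix $\mathcal M$, with rows indexed by points.

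Put $s=\delta^2$. Call $v\in\Sigma$ \emph{good} if:
\begin{itemize}
\item $p>\delta$;
\item at least $R/2$ of the points $z_1,\dots,z_R$ have $|z_i|_v\le p^s$;
\item $|\pi u_v|_v\ge p^{-\delta^3}$;
\item every nonzero coefficient $b$ of a chosen relation has $|\log|b|_v|\le\delta^{c'}\log p$.
\end{itemize}
Here $c'=O(1)$ is sufficiently large. By the height bounds and \eqref{lower}, the places that are not good contribute at most $2\delta+4\eta/\delta^2$ to the sum in (i).

\smallskip\noindent\emph{Step 3: alternative {\rm(a)} does not occur at a good place.}
Let $v$ be good, and let $(\Delta,F)$ be a pair in its list that is used by some $z_i$. Put $\rho=p^{1/(3\delta)}$. Rescale the coordinates to coordinates $\xi$ in which $\rho\Delta$ is the unit polydisc. Lemma~\ref{local} applies to $F-u_v$, divided by a scalar of norm $p^{s^{c_0}}$.

Suppose that (a) holds, and complete $\CC_v(Z)$ for the given norm. We get an extension of degree at most $\delta<p$ of the completion of $\CC_v(\xi_I)$. The value group of the latter is divisible, so the extension is unramified. Hence $\partial/\partial\xi_j$ extends with operator norm at most $1$, and $\partial_j$ with norm at most $p$. The relations $Q$ show that $A_{j,\alpha}$ and $\omega(\partial_j)$ have norm at most $p^{\delta^{O(1)}}$. Since $F$ is horizontal,
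\[
\omega(\partial_j)u_v=-\omega(\partial_j)(F-u_v)-\partial_j(F-u_v).
\]
Applying \eqref{identity} to $u_v$ now gives
\[
|\pi u_v|_v\le p^{\,\delta^{O(1)}-m/(3\delta^2)}.
\]
For a suitable $m=\delta^{O(1)}$ this contradicts the goodness of $v$. Fix such an $m$, so that (b) holds.

\smallskip\noindent\emph{Step 4: the determinant.}
Put $k=D\delta^{\kappa/N}$ and let $v$ be good. Divide each row of $\mathcal M$ with $|z_i|_v\le p^s$ by a scalar of norm $p^{(s+1)D}$. On the rows assigned to one pair $(\Delta,F)$, the columns become values of integral polynomials in $\xi$, at points with $|\xi|\le1/\rho$ where $F=u_v$.

Expand these polynomials as in (b). The terms of degree at least $3\delta k$ are divisible by $p^k$ at these points, and there remain at most $2^N(\delta m)^N(3\delta k)^{e-1}$ monomials. Adding over all pairs, our $R/2$ or more rows are congruent modulo $p^k$ to an integral matrix of rank at most
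\[
\delta^{O(1)}k^{e-1}\le\delta^{O(1)-\kappa/N}D^e\le R/4,
\]
provided that $\kappa$ is large. Expanding multilinearly in these rows gives
\[
|\det\mathcal M|_v\le p^{(s+1)DR-kR/4}\prod_{i\le R}\max(1,|z_i|_v)^D\le p^{-kR/8}\prod_{i\le R}\max(1,|z_i|_v)^D .
\]
At all other places use the trivial bound. The product formula yields
\[
\frac k8\sum_{v\text{ good}}w_v\log p_v\le D\eta+\log R .
\]
For large $\kappa$ the good places thus contribute at most $\eta/\delta^2$. Together with Step 2, this proves (i). \qed

\section{Normalized families}\label{s:norm}

\subsection{Rigidity}
Consider a polarized abelian scheme over a smooth connected quasi-projective complex variety. By {\sc Deligne} \cite[1.12--1.13]{De}, its complex variation of Hodge structure is a direct sum
\[
\bigoplus_j\mathbb S_j\otimes M_j .
\]
Here the $\mathbb S_j$ are variations on pairwise non-isomorphic irreducible local systems, and the $M_j$ are constant Hodge structures. Only two Hodge types occur in the sum. So either $\mathbb S_j$ has two types and $M_j$ has one, or $\mathbb S_j$ has one type. We call the summand \emph{moving} in the first case and \emph{static} in the second. The moving part and the static part are defined over $\mathbb R$. The largest $\nabla$-stable subsheaf of $\Fil$ is the intersection of $\Fil$ with the static part.

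Suppose that the family has an endomorphism $\iota$ with $\iota^2=-1$. We call it \emph{normalized} if $\iota$ acts as $\sqrt{-1}$ on the largest $\nabla$-stable subsheaf of $\Fil$. Equivalently, the Hodge decomposition of the static part is the eigenspace decomposition of $\iota$, with $\sqrt{-1}$ on $\Fil$.

This property is unchanged by dominant base change, by $\operatorname{Aut}(\CC/\QQ(\sqrt{-1}))$, and by horizontal isomorphisms respecting $\Fil$ and $\iota$. It is also preserved by any base change that is surjective on fundamental groups.

\begin{lemma}\label{rigid}
A horizontal map between the cohomology bundles of two normalized families that commutes with $\iota$ preserves the Hodge decomposition. If there is an invertible such map, the two families are isogenous.
\end{lemma}

\begin{proof}
View the map as an endomorphism of the direct sum of the two variations. It acts through the spaces $M_j$. On a moving summand $M_j$ has one Hodge type, and on the static part the Hodge decomposition is given by $\iota$. This proves the first statement. The space of such maps is defined over $\QQ$, which gives the second.
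\end{proof}

\subsection{Counting isogenous families}
The next proof detects algebraic integral curves by Wronskians, as in the theory of extactic varieties \cite{Pe}.

\begin{lemma}\label{count}
Let $W\subset X_{g,\CC}$ be a smooth irreducible locally closed subvariety of positive dimension. Let $\psi_1,\dots,\psi_m\colon W\to X'_{16g}$ be distinct morphisms whose graphs have degree at most $\delta$, where $\delta\ge2$. If the corresponding families are normalized and mutually $\iota$-isogenous, then $m\le\delta^{O(1)}$.
\end{lemma}

\begin{proof}
Let $C\subset W$ be a general linear section of dimension $1$. The $\psi_j$ remain distinct on $C$, and they remain normalized by the Lefschetz theorem for $\pi_1$. Losing a bounded factor in $m$, we may assume that every $\psi_j(C)$ meets one fixed affine open set $U\subset X'_{16g}$, on which $H$ has a frame adapted to $\Fil$. Write $\nabla=d+\Gamma$ in this frame. Let $\tau$ be a nonconstant coordinate on $C$, and let a dot denote $d/d\tau$.

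The isogenies give horizontal isomorphisms $u=u_j\colon\psi_1^*H\to\psi_j^*H$ respecting $\Fil$ and $\iota$. They satisfy
\[
\dot u=u\,\Gamma(\dot\psi_1)-\Gamma(\dot\psi_j)\,u .
\]
The block $\Fil\to H/\Fil$ of this equation expresses the Kodaira--Spencer image of $\dot\psi_j$ through $u$ and $\dot\psi_1$. Fix a left inverse of the Kodaira--Spencer map on $U$. We obtain a rational vector field $\partial$ on $C\times U\times\mathrm{GL}_{32g}$, independent of $j$, such that:
\begin{itemize}
\item $\partial\tau=1$, and $\partial$ has degree $\delta^{O(1)}$ and poles over only finitely many points of $C$;
\item along any integral curve of $\partial$, the matrix $u$ is a horizontal isomorphism;
\item each curve $C_j=\{(c,\psi_j(c),u_j(c))\}$ is an integral curve.
\end{itemize}
We remove from $C$ the points over which $\partial$ has poles.

The residues are nilpotent, so $u_j$ extends to an isomorphism of the canonical extensions over the smooth completion of $C$. Therefore every affine coordinate $a$ has degree $\delta^{O(1)}$ on $C_j$. So the monomials $\tau^\mu a^\nu$, with $\mu,\nu$ up to a suitable bound $\delta^{O(1)}$, are linearly dependent on $C_j$. Their Wronskian with respect to $\partial$ vanishes there. Let $E_0$ be the closed set on which these Wronskians vanish, for all coordinates $a$, and on which $u$ respects $\Fil$ and $\iota$. It has degree $\delta^{O(1)}$ and contains every $C_j$.

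If $\partial$ is not tangent to a component $E$, there is a polynomial $P$ of degree at most $\deg E$ that vanishes on $E$ while $\partial P$ does not. Every $C_j\subset E$ lies in $E\cap\{\partial P=0\}$, so we may replace $E$ by this intersection. After $O(1)$ rounds, the $C_j$ are covered by $\delta^{O(1)}$ irreducible subvarieties $E\subset E_0$ to which $\partial$ is tangent.

Let $(c,y,u)$ be a smooth point of such an $E$. The integral curve through it stays in $E_0$, so the vanishing of the Wronskians makes it algebraic. The two families on this curve are horizontally isomorphic, compatibly with $\Fil$ and $\iota$, so both are normalized. By Lemma~\ref{rigid}, $A_y$ is isogenous to $A_{\psi_1(c)}$. Isogeny classes are countable, so the image of $E$ in $C\times U$ is a curve. Hence $E$ contains at most one $C_j$.
\end{proof}

\subsection{Normalizing a family}

\begin{proposition}\label{normalize}
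Let $W\subset X_g$ be a smooth, locally closed, geometrically irreducible subvariety over a number field $K$. Suppose that it has positive dimension and degree at most $\delta$, where $\delta\ge2$. There are an extension $K'/K$ of degree $\delta^{O(1)}$ containing $\sqrt{-1}$, and a quasi-finite $K'$-morphism $\psi\colon W\to X'_{16g}$, such that:
\begin{enumerate}
\item the family defined by $\psi$ is normalized;
\item the graph of $\psi$ has degree $\delta^{O(1)}$;
\item $\psi$ maps any finite set of mutually isogenous points into $O(1)$ $\iota$-isogeny classes.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} Let $V$ be the integral cohomology local system of the universal family on $W(\CC)$. Put $\Lambda=V\otimes\ZZ[\iota]$, where $\iota^2=-1$. Keep the given Hodge decomposition on the moving part of $\Lambda$. On the static part, replace it by the eigenspace decomposition of $\iota$. This is a variation of Hodge structure of weight one.

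Every flat $\iota$-invariant alternating form on $\Lambda_{\mathbb R}$ is compatible with the new Hodge structure. Indeed, the two parts are orthogonal. Compatibility is automatic on the moving part, and it is $\iota$-invariance on the static part. Some such real form is a polarization. On the moving part take the old one. On the static part combine $\iota$ with the old Hodge inner product, which is flat there. Positivity is an open condition, so there is an integral $\iota$-invariant polarization.

We now use {\sc Zarhin}'s trick \cite{Za}. Let $\Lambda^\vee\supset\Lambda$ be the dual lattice. Choose $q\in M_4(\ZZ)$ such that $q^tq$ is a scalar congruent to $-1$ modulo the exponent of $\Lambda^\vee/\Lambda$. The lattice
\[
\{(a,b)\in(\Lambda^\vee)^4\oplus(\Lambda^\vee)^4: b-qa\in\Lambda^4\}\simeq(\Lambda^\vee)^4\oplus\Lambda^4
\]
is unimodular and $\iota$-stable, and its monodromy is trivial modulo $3$. It defines a map $\psi\colon W\to X'_{16g}$, which is algebraic by \cite{Bo} and satisfies (1).

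The Chern form of the new Hodge bundle is $16$ times the old one, since static parts have no curvature. So $\psi$ is quasi-finite, and (2) holds.

\emph{Field of definition.} Let $\sigma\in\operatorname{Aut}(\CC/K(\sqrt{-1}))$. The conjugate $\psi^\sigma$ also satisfies (1) and (2). The $\ell$-adic local system $V\otimes\QQ_\ell$ descends to $K$, so it is isomorphic to its conjugate. Hence the $\QQ_\ell$-local systems of $\psi$ and $\psi^\sigma$ are isomorphic, compatibly with $\iota$. The same then holds over $\QQ$, and by Lemma~\ref{rigid} the two families are $\iota$-isogenous. Lemma~\ref{count} shows that $\psi$ has $\delta^{O(1)}$ conjugates. This gives $K'$.

\emph{Isogeny classes.} Let $\cP$ be a finite set of points isogenous to one abelian variety $A$. Identify the fibres of $V$ at these points along paths. Let $\mathfrak A_0\subset\End(V_\QQ)$ be the semisimple algebra spanned by the monodromy. Put $\mathfrak A=\mathfrak A_0\otimes\QQ(\iota)$ and $\mathbf G=\mathfrak A^\times$. By Lemma~\ref{rigid} the commutant of $\mathfrak A$ consists of Hodge endomorphisms. So the Mumford--Tate group $\mathbf M$ of $\bigoplus_{x\in\cP}\Lambda_{x}$ lies in $\mathbf G^\cP$.

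We have $\mathfrak A_0\otimes\CC=\bigoplus_j\End(\mathbb S_j)$, and our construction does not change its Hodge structure. So the image of $\mathbf M$ in $(\mathbf G^{\rm ad})^\cP$ is a quotient of the Mumford--Tate group of $A$. Its image in $(\mathbf G^{\rm ab})^\cP$ lies in the diagonal, because a continuous family of cocharacters of a torus is constant. Therefore $\dim\mathbf M=O(1)$.

We finish by counting weights, as in \cite{Or}. The Galois and Weyl conjugates of the Hodge cocharacter span the rational cocharacter space of a maximal torus of $\mathbf M$. Each weight occurring in some $\Lambda_x$ pairs with each of these conjugates to $0$ or $1$. So at most $2^{\dim\mathbf M}$ weights occur in all. The pair $(\Lambda_x\otimes\QQ,\iota)$ is determined by the weights, with multiplicity, on the two eigenspaces of $\iota$. This proves (3).
\end{proof}

\section{Conductors and discriminants in a large isogeny class}\label{s:disc}

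In this section $X=X_G$ and $X'=X'_G$, for a fixed dimension $G$.

\begin{proposition}\label{small}
There is a constant $c$ with the following property. Let $K$ be a number field of degree $d$ containing $\sqrt{-1}$, and let $t\ge2d$ be an integer. Let $W\subset X'_{\Qb}$ be an irreducible closed subvariety of degree at most $t$, on whose smooth locus the universal family is normalized. Let $\cP\subset W\cap X'(K)$ consist of $M\ge t^c$ mutually $\iota$-isogenous points. Suppose that every proper closed subset of $W$ of degree at most $t^c$ contains fewer than $M/t^c$ of them. Then some $y\in\cP$ satisfies
\[
r(y)\le h(A_y)/t+t^c .
\]
\end{proposition}

\subsection{Charts}
A \emph{chart} is an affine open subset $V\subset\oX_\QQ$ with the following data:
\begin{itemize}
\item \'etale coordinates $q_j$, some of which define the boundary components meeting $V$;
\item a finite list of generators of $\cO(V)$, including the $q_j$;
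\item a frame of $H$ adapted to $\Fil$.
\end{itemize}
A point of $X$ and a point of $\oX$ always lie in a common chart. So we can fix finitely many finite coverings of $\oX$ by charts such that the affine sets $U=X\cap\bigcap V$, one for each covering, cover $X$. Spread all these data out away from finitely many primes.

Let $L$ be the Galois closure of $K$ over $\QQ$. Let $v$ be a place of $L$ with $p>c_1d$, where $c_1$ is a large constant. Every $x\in X(K)$ is $v$-integral in some chart of each covering. By the \emph{lower block} of a map between fibres of $H$ we mean the induced map $\Fil\to H/\Fil$.

\subsection{Ramified primes}\label{ss:ram}
Suppose that $A_x$ has good reduction at $v$, and let $\sigma$ lie in the inertia group of $v$. Then $|\sigma a-a|_v\le p^{-1/d}$ for all $v$-integral $a\in K$. The ideal defined by this inequality has topologically nilpotent divided powers. Modulo it, $A_x$ and $A_{\sigma x}$ coincide, and so do $f$ and $\sigma f$ for each $K$-homomorphism $f\colon A_x\to A_y$. Crystalline cohomology \cite{BO} therefore gives isomorphisms
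\begin{equation}\label{funct1}
P_v(x)\colon H_x\otimes\CC_v\to H_{\sigma x}\otimes\CC_v,\qquad P_v(x)\,f^*=(\sigma f)^*P_v(y).
\end{equation}
In a chart where $x$ is integral, $P_v(x)=P(x,\sigma x)$, where $P$ is the Taylor series of parallel transport:
\begin{equation}\label{series1}
P(x,x')=\sum_\alpha\frac{\tau^\alpha}{\alpha!}M_\alpha(x'),\qquad\tau_j=q_j(x)-q_j(x').
\end{equation}
Here $M_\alpha$ is the matrix of $\nabla^\alpha$ on the frame. Its entries are $v$-integral polynomials of degree $O(|\alpha|)$ in the generators and the inverses of the boundary coordinates.

The linear term of \eqref{series1} dominates all later terms, and its lower block is the Kodaira--Spencer image of $\tau$. So
\begin{equation}\label{block1}
|\text{lower block of }P_v(x)|_v=\max_j|q_j(x)-q_j(\sigma x)|_v .
\end{equation}
This is nonzero if $\sigma x\ne x$, since \'etale coordinates are injective on a residue disc.

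\subsection{Bad primes}\label{ss:bad}
Let $q=q_j$ be a boundary coordinate in a chart, and let $\Gamma_j$ be the connection matrix of $q\,\partial/\partial q$. Let $\theta$ be the action of this vector field on the module $E$ of sections of $\End(H)$. The residue is nilpotent, so $\theta^bE\subset qE$ for some $b=O(1)$. Moreover
\[
(a-\theta)^b(q^ae)=q^a(-\theta)^be\in q^{a+1}E\qquad(e\in E).
\]
Put $\Pi_n=\prod_{a=1}^n(1-\theta/a)^b$. By integrability, the covariant derivative of $\Gamma_j$ along each logarithmic coordinate vector field lies in $qE$. It follows that $\Pi_n\Gamma_j-\Pi_{n-1}\Gamma_j$ and $\nabla(\Pi_n\Gamma_j)$ have the form $n!^{-b}q^n$ times a $v$-integral polynomial of degree $O(n)$ in the generators. We obtain a horizontal series
\begin{equation}\label{series2}
N_j=\lim_n\Pi_n\Gamma_j=\Gamma_j+\sum_{n\ge1}n!^{-b}q_j^ne_n,\qquad\deg e_n=O(n).
\end{equation}

Suppose that $A_x$ has bad reduction at $v$, and that $x$ is integral in our chart. Let $m_j\ge0$ be the order of $q_j(x)$ for the normalized discrete valuation of $K$ under $v$. Summing over the boundary coordinates with $m_j>0$, put $N_v(x)=\sum_jm_jN_j(x)$. We claim that
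\begin{equation}\label{funct2}
N_v(x)\,f^*=f^*N_v(y)\qquad\text{for every homomorphism }f\colon A_x\to A_y .
\end{equation}

Over the completed local ring of $\oX$ at the reduction of $x$, the universal family is given by {\sc Mumford}'s construction, with a character lattice $\mathsf X$ and a period lattice $\mathsf Y$. The bundle $H$ has a horizontal quotient $\mathsf X\otimes\cO$ and a horizontal subbundle $\Hom(\mathsf Y,\cO)$, both with trivial connection. The order along $q_j=0$ of the period pairing defines a horizontal composite
\[
H\to\mathsf X\otimes\cO\to\Hom(\mathsf Y,\cO)\to H .
\]
Up to a universal sign, it reduces modulo $q_j$ to the residue \cite[III.9]{FC}, \cite[\S1]{MP}. Applying $\Pi_n$ to its difference with $\Gamma_j$ shows that it equals $N_j$. So $N_v(x)$ is the same composite formed with the monodromy pairing of $A_x$. This is the monodromy operator of \cite{CI}. It is functorial, which proves \eqref{funct2}.

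We have $|N_j(x)-\Gamma_j(x)|_v<1$ when $m_j>0$. The injectivity of the logarithmic Kodaira--Spencer map therefore gives
\begin{equation}\label{block2}
|\text{lower block of }N_v(x)|_v=\max_j|m_j|_v\ge1/\max_jm_j .
\end{equation}

\subsection{Convergence}\label{ss:conv}
Let $t'\ge c_1d$. In \eqref{series1}, call the differences of the generators at $x$ and $x'$ the \emph{small} variables. In \eqref{series2}, call $q_j$ small. Suppose that all variables occurring in the series have norm at most $p^{1/t'}$, and that the small ones have norm at most $p^{-1/d+1/t'}$. Then the terms of order $n\ge1$ have norm at most
\[
p^{-n/d+O(n/t')+O(n/p)} .
\]
For large $c_1$, both series converge on this region and are bounded by $p^{O(1)}$.

Both are horizontal there. For \eqref{series2} this follows from the form of $\nabla(\Pi_n\Gamma_j)$. For \eqref{series1} we need that $x$ equals the point $x''$ obtained from $x'$ and $\tau$ by Taylor's formula. The two points have the same \'etale coordinates. In the scheme of such pairs the diagonal is cut out by a fixed idempotent. This idempotent has norm less than $1$ at $(x,x'')$, and so vanishes there.

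\subsection{Proof of Proposition~\ref{small}}
Losing a bounded factor in $M$, we may assume that all points $y_i$ of $\cP$ lie in the preimage $U'\subset X'$ of one set $U$. We prove the inequality for $y_1$.

The maps $f-\iota f\iota$ span, over $\QQ$, the homomorphisms commuting with $\iota$. So Lemma~\ref{MW} gives $\iota$-isogenies $\varphi_i\colon A_{y_1}\to A_{y_i}$ over $K$ with $|\varphi_i|\le(2d\,h(A_{y_1}))^{O(1)}$. Let $\Phi_1\colon H_{y_1}\to K^{2G}$ be the frame of one of the charts, and put $\Phi_i=\Phi_1\varphi_i^*$.

Let $Y_0$ be the affine variety of pairs $(y,\Phi)$, where $y\in U'$ and $\Phi$ is a trivialization of $H_y$. Write points of $Y_0\times Y_0$ as $(y,\Phi,y',\Phi')$. Embed this product by a fixed list of coordinates that includes, for each chart of the covering:
\begin{itemize}
\item the generators at $y$ and at $y'$, and their differences;
\item the inverses of the boundary coordinates at $y$ and $y'$;
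\item the entries of $\Phi^{\pm1}$ and $\Phi'^{\pm1}$ in the frame of the chart.
\end{itemize}
A $2G\times2G$ matrix $u$ defines the map $\Phi'^{-1}u\Phi\colon H_y\to H_{y'}$. In this trivialization the Gauss--Manin connection on $\Hom(H_y,H_{y'})$ has the form $d+\omega$.

\smallskip\noindent\emph{The places.}
Let $k\subset K$ be the field of definition of the image of $y_1$ in $X$. The primes $p\le c_1d$ contribute $(2d)^{O(1)}$ to $r(y_1)$, by the standard bound for the different. Larger primes are at most tamely ramified. Their contribution is at most $\sum w_v\log p_v$, summed over the places $v$ of $L$ where $A_{y_1}$ is bad or $k$ is ramified.

Put the bad places in a set $\Sigma_1$. At each remaining place, some element $\sigma$ of the inertia group is nontrivial on $k$. Sort these places into sets $\Sigma_\sigma$ according to $\sigma|_K$. There are at most $d$ sets in all, and each $\sigma$ fixes $\sqrt{-1}$.

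\smallskip\noindent\emph{The data.}
Fix one set $\Sigma_\sigma$, allowing $\sigma=1$. Let $Y=Y_0\times Y_0$ if $\sigma\ne1$, and let $Y$ be the diagonal if $\sigma=1$. Put
\[
z_i=(y_i,\Phi_i,\sigma y_i,\sigma\Phi_i),\qquad
u_v=\begin{cases}(\sigma\Phi_1)\,P_v(y_1)\,\Phi_1^{-1}&\text{if }\sigma\ne1,\\ \Phi_1\,N_v(y_1)\,\Phi_1^{-1}&\text{if }\sigma=1.\end{cases}
\]
By \eqref{funct1} and \eqref{funct2}, the matrix $u_v$ is unchanged if the index $1$ is replaced by any $i$.

Put $J=\Phi_1\iota^*\Phi_1^{-1}$ and $\gamma(u)=(\sigma J)u-uJ$, so that $\gamma(u_v)=0$. Let $\pi$ be the projection onto the lower block. By Lemma~\ref{MW}, the $z_i$, $\gamma$ and $\pi$ have height at most some $\eta=O(h(A_{y_1})+\log2d)$.

We apply Proposition~\ref{det} with a sufficiently large fixed power $t'$ of $t$. The nonzero differences in \eqref{block1}, and the changes of frame between charts, have height $O(\eta)$. In \eqref{block2} we have $\log m_j\le m_j\le d\log|q_j(y_1)|_v^{-1}$. So the sum in \eqref{lower} is $O(d\eta)$, as required.

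Given $v$ and $s\ge t'$, we make the list of pairs $(\Delta,F)$ as follows.
\begin{itemize}
\item If $\sigma\ne1$, take one pair for each chart, with $F=\Phi'P\Phi^{-1}$.
\item If $\sigma=1$, take one pair for each chart and each tuple of integers $0\le m_j\le ds$, with $F=\sum m_j\Phi N_j\Phi^{-1}$.
\end{itemize}
Give radius $p^{-1/d}$ to the small variables, radius $1$ to the other variables of the series \eqref{series1} or \eqref{series2}, and radius $p^s$ to all remaining coordinates. A point with $|z_i|_v\le p^s$ has $m_j\le ds$, because $1/q_j$ is a coordinate. By \S\S\ref{ss:ram}--\ref{ss:conv}, the hypotheses of Proposition~\ref{det} hold with $c_0=O(1)$.

\smallskip\noindent\emph{Conclusion.}
Suppose that alternative (ii) holds, with a variety $Z$ and a matrix $u$. The conditions
\[
y\in W,\qquad y'\in\sigma W,\qquad\Phi\iota^*\Phi^{-1}=J,\qquad\Phi'\iota^*\Phi'^{-1}=\sigma J
\]
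hold at every $z_i$ and are given by equations of degree at most $t'$. So they hold on $Z$.

The closure of the image of $Z$ in $W$ has degree $t^{O(1)}$ and contains at least $M/t^{O(1)}$ points of $\cP$. For large $c$ it must be $W$. In the same way $Z$ dominates $\sigma W$. Hence both families on the smooth locus of $Z$ are normalized.

The map $\Phi'^{-1}u\Phi$ is horizontal and commutes with $\iota$. By Lemma~\ref{rigid} it preserves $\Fil$ on the smooth locus, and therefore on all of $Z$. At a point $z_i\in Z$ this says that $\pi(u)=0$, a contradiction.

So (i) holds for every $\sigma$, and
\[
r(y_1)\le d\,\big(\eta/t'+t^{O(1)}\big)+(2d)^{O(1)}\le h(A_{y_1})/t+t^c. \qed
\]

\section{Proof of the main results}

\subsection{Proof of Theorem~\ref{B}}
Let $c$ be large. No exponent $O(1)$ in this proof depends on it. Suppose that $\cP\subset X_g(K)$ is a finite set of more than $T^{\circ c}(2d)$ mutually isogenous points. Lemma~\ref{closure} gives $\delta\ge2d$ and a variety $Z$ in the closure of $X_g$. Put $M=\#(\cP\cap Z)$, so that $M>T(\delta)$.

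The equations of $Z$ of degree at most $\delta$ are those vanishing on $\cP\cap Z$, so $Z$ is defined over $K$. The singular locus of $Z$ lies in a hypersurface of degree $\delta^{O(1)}$ that does not contain $Z$. So the smooth locus $W$ of $Z\cap X_g$ contains at least $M/2$ of the points.

Apply Proposition~\ref{normalize} to $W$. The fibres of $\psi$ have at most $\delta^{O(1)}$ points. So $\psi(\cP\cap W)\subset X'_{16g}(K')$ contains a set $\cP'$ of at least $M/\delta^{O(1)}$ mutually $\iota$-isogenous points. Let $W'$ be the closure of $\psi(W)$. Choose $c_2=O(1)$ such that $\delta^{c_2}$ exceeds $\delta$, $[K':\QQ]$ and $\deg W'$, and put
\[
t=2\lceil S(\delta^{c_2})\rceil .
\]
For large $c$, the number $T(\delta)$ exceeds each quantity $t^{O(1)}$ that occurs below.

Consider a proper closed subset of $W'$ of degree $t^{O(1)}$. Its preimage in $W$ lies in a hypersurface of degree $t^{O(1)}$ that does not contain $Z$. So the subset contains fewer than $M/T(\delta)$ points of $\cP'$. Proposition~\ref{small} therefore applies, and gives $y\in\cP'$ with $r(y)\le h(A_y)/t+t^{O(1)}$. By \eqref{Sz},
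\[
h(A_y)\le\tfrac t2\,(1+r(y))\le\tfrac12h(A_y)+t^{O(1)} .
\]
Thus $h(A_y)\le t^{O(1)}$, and Lemma~\ref{MW}(2) gives $\#\cP'\le t^{O(1)}$. Hence $M\le t^{O(1)}<T(\delta)$, a contradiction. \qed

\subsection{From isogeny classes to endomorphism rings}

\begin{lemma}\label{many}
Let $J=A_x$ with $x\in X_g(K)$. If at most $M$ points of $X_{4g}(K)$ are isogenous to $J^4$, then $|\disc\End(J)|\le(2M)^{O(1)}$.
\end{lemma}

\begin{proof}
Let $\mu_1\le\mu_2\le\cdots$ be the successive minima of $\cO=\End(J)$ for the norm $|\cdot|$. Then $1\le\mu_1\le\sqrt{2g}$. Since $\dagger$ is an automorphism of the lattice $\cO$, Hadamard's inequality gives $|\disc\cO|\le\prod\mu_i^2$.

Suppose that $\mu_{i+1}>B\mu_i$ with $B\ge\sqrt{2g}$. We construct a point of $X_{4g}(K)$ isogenous to $J^4$ for each prime $5\le p\le B$, and show that these points are distinct. This gives $B=O(M^2)$, and the lemma follows.

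Let $\cO_0\subset\cO$ be the saturated sublattice spanned by the elements of norm less than $\mu_{i+1}$. It has rank $i$ and contains $1$. Choose $\alpha\in\cO$ with primitive image in $\cO/\cO_0$.

The dot product on $\mathbb F_p^4$ is split. So there is a basis $e,f,e',f'$ with $e\cdot e'=f\cdot f'=1$ and all other products zero. The subgroup
\[
C_p=\{e'\otimes P+f'\otimes Q+e\otimes\alpha Q-f\otimes\alpha^\dagger P:\ P,Q\in J[p]\}\subset J^4[p]
\]
is defined over $K$ and is maximal isotropic for the Weil pairing. Hence $J_p=J^4/C_p$ has a principal polarization for which the quotient map $q$ satisfies $q^\dagger q=p$. Its $3$-torsion is rational, so it gives a point of $X_{4g}(K)$.

The map $\phi\mapsto q^\dagger\phi$ multiplies squared norms by $p$. It identifies $\Hom(J,J_p)$ with the lattice $\mathcal L$ of elements of $\cO^4$ that send $J[p]$ into $C_p$. Explicitly,
\[
\mathcal L/p\cO^4=\{e'\otimes a+f'\otimes b+e\otimes\alpha b-f\otimes\alpha^\dagger a:\ a,b\in\cO/p\}.
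\]
If $|\phi|\le\sqrt B\mu_i$, then $|q^\dagger\phi|<\mu_{i+1}$, so $q^\dagger\phi\in\cO_0^4$. These vectors span $\cO_0^4\otimes\QQ$, because $p\cO_0^4\subset\mathcal L$. So $\mathcal L_0=\mathcal L\cap\cO_0^4$ is the saturated span of the $\phi$ with $|\phi|\le\sqrt B\mu_i$. Its Gram determinant in $\Hom(J,J_p)$ therefore depends only on the polarized variety $J_p$.

An element of $\mathcal L_0$ has $a,b\in\cO_0/p$, and $b=1$ cannot occur because $\alpha\notin\cO_0+p\cO$. So $[\cO_0^4:\mathcal L_0]=p^j$ with $j>2i$. The Gram determinant is $p^{2j-4i}$ times that of $\cO_0^4$, and so it determines $p$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
By Lemma~\ref{VtoS} and Theorem~\ref{B}, isogeny classes of bounded dimension over fields of degree $O(d)$ have $(2d)^{O(1)}$ points. Replace $K$ by an extension of bounded degree over which $A$, $B$ and their duals have rational $3$-torsion. Their abelian subvarieties, and all homomorphisms between these, are then defined over $K$ \cite{Si2}. Parts (2)--(4) follow from (1) by arguments of a standard kind, for which compare \cite{MW3,Re}. We include them to keep track of the bounds.

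(1) The variety $J=(A\times A^\vee)^4$ has a principal polarization \cite{Za}. For the trace form, $\End(A)$ is an orthogonal direct summand of $\End(J)$. So its discriminant divides that of $\End(J)$, and Lemma~\ref{many} applies.

(2) Let $C$ be a simple abelian subvariety of $A\times B$ that is isogenous to a factor of $A$. By (1) for $C\times A$, the pairing $\Tr(f'f)$ between $\Hom(C,A)$ and $\Hom(A,C)$ has determinant at most $(2d)^{O(1)}$. For any polarizations, this determinant is the product of the two covolumes. Take reduced bases and a nonzero term in the expansion of the determinant. We find $f$ and $f'$ with $f'f\ne0$ and $|f||f'|\le(2d)^{O(1)}$.

Then $f'f$ is an isogeny of $C$ of degree $(2d)^{O(1)}$, and $C\times(\ker f')^0\to A$ is an isogeny of no larger degree. Fix representatives $C_j\subset A\times B$ for the simple factors. By induction, $A$ and $B$ are linked to products $\prod C_j^{a_j}$ and $\prod C_j^{b_j}$ by isogenies of degree $(2d)^{O(1)}$, in both directions. This proves (2).

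(3) By the last paragraph we may assume that $A$ is simple. If $A$ has complex multiplication, the bound is due to {\sc Silverberg} \cite{Si1}. Otherwise, let $P\in A(K)$ have order $n$. By (2) there is an isogeny $A/\langle P\rangle\to A$ of degree $m\le(2d)^{O(1)}$. Composing with the quotient map gives $\beta\in\End(A)$ of degree $nm$ that kills $P$.

Let $\Nrd$ be the reduced norm to $\QQ$. Since $\beta$ divides $\Nrd\beta$ in $\ZZ[\beta]$, we have $n\le|\Nrd\beta|$. Since $A$ is not CM, $\deg\beta\ge|\Nrd\beta|^2$. Hence $n\le m$, which bounds the exponent, and so the order, of $A(K)_{\rm tors}$.

(4) Suppose that $C_i[\ell]$ and $C_j[\ell]$ have a common nonzero Galois submodule, with $i\ne j$. Glue $C_i$ and $C_j$ along it to obtain an abelian variety $C$ over $K$. The projector $\epsilon$ onto $C_i$ is not an endomorphism of $C$, but $\ell\epsilon$ is. So $\ell\epsilon$ is a nonzero central nilpotent element of $\End(C)/\ell$. Therefore $\ell$ divides $\disc\End(C)$, and $\ell\le(2d)^{O(1)}$ by (1).

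For larger $\ell$, the socles of the $C_j[\ell]$ have no constituent in common, and the isogenies in (2) have degree prime to $\ell$. Then $A[\ell]\simeq B[\ell]$ forces $a_j=b_j$ for all $j$. \qed

\end{document}
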